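\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\hh}{\widehat h}
\newcommand{\Kb}{\overline K}
\newcommand{\eps}{\varepsilon}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{Definition}{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Lehmer's inequality for solvable points\\ on degenerate abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A$ be a geometrically simple abelian variety of dimension $g$ over a number field, with a place $v$ of toric rank $t\ge1$. We prove Lehmer's conjecture for the points of $A$ which are solvable by radicals. A non-torsion solvable point of degree $D$ has N\'eron-Tate height $\gg D^{-1}$ if $t\le g-2$, and $\gg D^{-1-\eps}$ for every $t\ge 1$. For arbitrary points the same bounds hold up to a power of the number of distinct ramification indices above $v$. We need neither complex multiplication nor ordinary or supersingular primes.
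\end{abstract}

\section{Introduction}

Let $A$ be an abelian variety of dimension $g$ over a number field $K$, and let $\hh$ be the N\'eron-Tate height of a symmetric ample line bundle. This height vanishes exactly on the torsion points, and division points show that its positive values accumulate at zero. The abelian Lehmer conjecture predicts how fast this can happen: we should have $\hh(P)\ge c/D$ for every non-torsion point $P$ of degree $D=[K(P):K]$. For geometrically simple $A$, David and Hindry \cite{DH} even expect $\hh(P)\ge cD^{-1/g}$. Table \ref{known} lists known bounds of the form $\hh(P)\gg D^{-\lambda-\eps}$.

\begin{table}[ht]
\centering\small
\begin{tabular}{|l|c|l|}
\hline
Restrictions & $\lambda$ & Reference\\ \hline\hline
none & $2g+1$ & Masser \cite{Ma}, see \cite{GR}\\ \hline
$A$ simple, complex multiplication & $1/g$ & Laurent \cite{La}, David, Hindry \cite{DH}\\ \hline
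$g=1$, non-integral $j$-invariant & $15/8$ & David \cite{Da}, after \cite{HS}\\ \hline
$g=1$, a supersingular prime & $1$ & Mello \cite{Me}\\ \hline
$g=1$, $K(P)/K$ Galois & $1$ & Galateau, Mah\'e \cite{GM}\\ \hline
\end{tabular}
\caption{Exponents in the abelian Lehmer problem}\label{known}
\end{table}

The results of \cite{La,DH,Me} rest on an endomorphism that lifts a power of Frobenius, which in general is not available. A place of bad reduction gives information of another kind. Baker \cite{Ba} for Tate curves, and Gubler \cite{Gu07} for totally degenerate abelian varieties, showed that small points are highly ramified at such a place. Pottmeyer \cite{Po} made Baker's theorem effective. His bound decays like $(e!)^{-2}$ when the ramification indices are at most $e$, and like $e^{-2}$ when the extension is Galois, so that the indices coincide.

In this paper we show that large ramification also forces a large height. The two principles meet at $e\approx D^{t/2g}$, where $t$ is the toric rank, and together they give Lehmer's inequality.

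\begin{Definition}
Let $v$ be a finite place of $K$. The \emph{toric rank} of $A$ at $v$ is the dimension of the toric part of its reduction over an extension of $K_v$ where $A$ is semistable. For $P\in A(\Kb)$ we denote by $J_v(P)$ the number of distinct integers among the ramification indices $e_{u\mid v}$, where $u$ runs over the places of $K(P)$ above $v$.
\end{Definition}

Let $K^{sol}$ be the union of the solvable Galois extensions of $K$. In the next two theorems, $A$ is geometrically simple and has toric rank $t\ge1$ at $v$. The implied constants depend only on $A$, $K$, the line bundle, $v$ and $\eps>0$.

\begin{Theorem}\label{solvable}
Every non-torsion point $P\in A(K^{sol})$ of degree $D$ satisfies
\[
\hh(P)\gg D^{-1}\quad\text{if } t\le g-2,\qquad\qquad \hh(P)\gg D^{-1-\eps}\quad\text{in all cases.}
\]
\end{Theorem}

The field $K(P)$ need not be Galois, and its normal closure may have degree exponential in $D$. For $g\ge2$ we know of no earlier bound for these points with an exponent better than Masser's $2g+1$. Solvability is used only to bound $J_v(P)$. Put $\kappa=20g(g+1)$.

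\begin{Theorem}\label{general}
Every non-torsion point $P\in A(\Kb)$ of degree $D$ satisfies
\[
\hh(P)\gg \frac{1}{J_v(P)^{\kappa}D}\quad\text{if } t\le g-2,\qquad \hh(P)\gg \frac1{J_v(P)^{\kappa}D^{1+\eps}}\quad\text{in all cases.}
\]
\end{Theorem}

This falls short of the full conjecture. We cannot remove the factor $J_v(P)^\kappa$, and the theorems do not cover abelian varieties with potentially good reduction everywhere.

In Section \ref{hyp} we show that a small point on a hypersurface of low degree has low degree itself. Section \ref{local} contains the estimates at $v$ which produce such hypersurfaces. The two theorems are proved in Section \ref{proofs}. In Section \ref{more} we treat non-simple varieties and Latt\`es maps, and obtain smaller exponents for tamely ramified points.

\section{Heights and hypersurfaces}\label{hyp}

Throughout Sections \ref{hyp}--\ref{proofs}, $A$ is geometrically simple. Passing to a power, we assume that the symmetric line bundle $L$ is very ample and normally generated. Degrees refer to $L$. Put $V_m=H^0(A,L^m)$ and $N_m=\dim_KV_m=m^gN_1$ for $m\ge1$.

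We rigidify $L$ and give it its canonical metrics, for which $[n]^*L\cong L^{n^2}$ is an isometry. At places of good reduction these are the model metrics. If $F\in V_m$ does not vanish at $y\in A(\Kb)$, then
\begin{equation}\label{height}
m\hh(y)=-\sum_un_u\log\|F(y)\|_u,\qquad n_u=\frac{[K(y)_u:\mathbb Q_u]}{[K(y):\mathbb Q]},
\end{equation}
where $u$ runs over the places of $K(y)$. Let $\omega(y)$ be the least $m\ge1$ such that a non-zero element of $V_m$ vanishes at $y$.

We use two standard estimates. The first is B\'ezout's inequality: in any intersection of divisors numerically equivalent to $L^m$, the components of codimension $i$ have total degree at most $(\deg A)m^i$. The second is Chardin's bound \cite{Ch}: if $X\subseteq A$ is a subvariety of pure dimension $d$, then the elements of $V_m$ vanishing on $X$ form a subspace of codimension at most $\binom{m+d}{d}\deg X\le(2m)^d\deg X$.

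Bases of the following kind have been used by Looper \cite{Lo}.

\begin{Lemma}\label{basis}
There are constants $c_w\ge0$, zero for almost all places $w$ of $K$, such that every $V_m$ has a basis whose elements have supremum norm at most $(2m)^{c_w}$ at each $w$.
\end{Lemma}

\begin{proof}
The sections in $[2]^*V_1\subseteq V_4$ have no common zero, so $\bigoplus_mV_m$ is finite over the algebra they generate. Hence there is an $m_0$ such that $V_m$ is the sum of the spaces $V_a\cdot[2]^*V_{m'}$ with $a\le m_0$ and $a+4m'=m$. By iteration, $V_m$ is spanned by products of at most $1+\log_4m$ sections $[2^j]^*s$, with $s$ taken from fixed bases of $V_0,\dots,V_{m_0}$. Pull-back by $[2]$ preserves supremum norms, and the finitely many sections $s$ have norm at most $1$ at almost all places.
\end{proof}

Let $\Lambda_m\cong\mathbb Z^{N_m}$ be the group generated by such a basis.

\begin{Lemma}\label{aux}
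There is a constant $c_1$ with the following property. Let $y\in A(\Kb)$, let $U$ be a finite set of finite places of $K(y)$, and let $\Lambda'\subseteq\Lambda_m$ be a subgroup of index at most $\exp(\beta N_m)$. Suppose that $\log\|F(y)\|_u\le-\Gamma$ for all $F\in\Lambda'$ and $u\in U$, and that
\[
\Gamma\sum_{u\in U}n_u>\beta+c_1\log(2m)+m\hh(y).
\]
Then $\omega(y)\le m$.
\end{Lemma}

\begin{proof}
By the box principle, $\Lambda'$ contains an $F\ne0$ whose coordinates have absolute value at most $\exp\beta$. Its norm is at most $(2m)^{c_w}$ at a finite place $w$, and at most $N_m(2m)^{c_w}\exp\beta$ at an infinite one. For suitable $c_1$, the assumption $F(y)\ne0$ contradicts \eqref{height}.
\end{proof}

The main result of this section is the following.

\begin{Proposition}\label{position}
Let $0<\eps\le1$ and let $\Delta$ be sufficiently large in terms of $\eps$. If $y\in A(\Kb)$ satisfies $\omega(y)\le\Delta$ and $\hh(y)\le\Delta^{-1-\eps}$, then $[K(y):K]\le(\deg A)\Delta^{g(1+\eps)}$.
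\end{Proposition}

This is a statement of effective Bogomolov type. For tori, such results are due to Amoroso and David \cite{AD} and to Amoroso and Viada \cite{AV}. Galateau \cite{Ga} bounded the essential minimum on abelian varieties with sufficiently many ordinary primes. We prove the version we need, which has no hypothesis on reduction. The first lemma is of a type that goes back to Dobrowolski \cite{Do}; compare \cite{DH}.

\begin{Lemma}\label{primes}
Let $X\ne A$ be a $K$-irreducible subvariety of dimension $d$. Then $\deg[\ell]X=\ell^{2d}\deg X$ for all but $O(\log(2\deg X))$ primes $\ell$.
\end{Lemma}

\begin{proof}
Let $X_0$ be a geometric component of $X$. Its stabilizer $S=\bigcap_{x\in X_0}(X_0-x)$ is finite because $A$ is simple. Since $X_0$ is cut out by sections of $L^{\deg X_0}$, B\'ezout's inequality gives $|S|\ll(\deg X)^g$. We discard the primes dividing $|S|$. For any other prime, $[\ell]$ is birational on each geometric component of $X$ and multiplies its degree by $\ell^{2d}$.

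Let $\ell_1,\dots,\ell_s$ be remaining primes for which $[\ell_j]$ identifies two components. By transitivity of the Galois action we may take these to be $X_0$ and $X_0+\tau_j$, with $\tau_j$ of order $\ell_j$. Put $n=\ell_1\cdots\ell_{j-1}$. As $\tau_j\notin S+A[n]$, the conjugate varieties $[n]X_0$ and $[n](X_0+\tau_j)$ are distinct, and $[\ell_j]$ identifies them. So $[n\ell_j]X_0$ has at most half as many conjugates as $[n]X_0$. Hence $2^s\le\deg X$.
\end{proof}

The next lemma uses that $[\ell]$ factors through Frobenius in characteristic $\ell$. The point is the factor $\ell^d$ in place of $\ell^{2d}$.

\begin{Lemma}\label{insep}
For every $r\ge1$ there is a constant $C$ with the following property. Let $\ell\ge C$ be prime, and let $X$ be a $K$-irreducible subvariety of dimension $d$ and codimension $i\ge1$ with $\deg X\le\ell^r$. Put $\Delta'=C(\ell^d\deg X)^{1/i}$. If $y\in X(\Kb)$ and $\hh(\ell y)\le1/\Delta'$, then $\omega(\ell y)\le\Delta'$.
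\end{Lemma}

\begin{proof}
Let $w\mid\ell$ be a place of $K$. For large $C$, the prime $\ell$ is odd and unramified in $K$, we have $c_w=0$, and $A$ has good reduction $\bar A$ at $w$. Let $\mathcal V_m\supseteq\Lambda_m$ be the module of sections of $L^m$ on the abelian scheme over $\mathcal O_w$. Then $\mathcal V_m/\ell\mathcal V_m=H^0(\bar A,\bar L^m)$. Let $\bar X$ be the scheme-theoretic special fiber of the closure of $X$. The sections vanishing on $X$ form a saturated submodule of $\mathcal V_m$. By Chardin's bound, vanishing on $\bar X$ therefore imposes at most $(2m)^d\deg X$ conditions on $H^0(\bar A,\bar L^m)$. The same holds for the Frobenius twists $\bar A',\bar L',\bar X'$.

Write $[\ell]=\mathrm{Ver}\circ\mathrm{Fr}$, where $\mathrm{Fr}:\bar A\to\bar A'$ is the relative Frobenius. The symmetric bundle $\mathcal N=\mathrm{Ver}^*\bar L\otimes\bar L'^{-\ell}$ has trivial pull-back under $\mathrm{Fr}$, so $\mathcal N^{\ell^2}\cong[\ell]^*\mathcal N$ is trivial. Thus $\mathcal N$ lies in $\mathrm{Pic}^0$, and being symmetric it is also killed by $2$. Hence $\mathrm{Ver}^*\bar L\cong\bar L'^{\ell}$.

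Put $a=\lfloor(2^d\ell^d\deg X)^{1/i}\rfloor+1$, so that $N_a>(2\ell a)^d\deg X$. There is then a $\Phi\in\mathcal V_a$ with non-zero reduction $\bar\Phi$ such that $\mathrm{Ver}^*\bar\Phi$ vanishes on $\bar X'$. It follows that $[\ell]^*\bar\Phi$ vanishes on $\bar X$. The reduction of $y$ modulo $\ell$ factors through $\bar X$ at every place above $w$. So $z=\ell y$ satisfies $\|\Phi(z)\|_u\le1/\ell$ for all $u\mid w$.

Let $n=[K:\mathbb Q]$, let $T\ge1$ be an integer, and put
\[
m=2gn^2Ta,\qquad I=\sum_{j=0}^T\ell^{T-j}\Phi^j\mathcal V_{m-ja}\subseteq\mathcal V_m .
\]
Every $F\in I$ has $\|F(z)\|_u\le\ell^{-T}$ for all $u\mid w$, and these places have $\sum n_u\ge1/n$. Filtering by powers of $\ell$, we see that the length of $\mathcal V_m/I$ is at most
\[
\sum_{j=1}^T(N_m-N_{m-ja})\le T\,\frac{gTa}{m}\,N_m=\frac{TN_m}{2n^2}.
\]
The residue field has at most $\ell^n$ elements. So we may use Lemma \ref{aux} with $\Lambda'=\Lambda_m\cap I$, $\Gamma=T\log\ell$ and $\beta=(T\log\ell)/2n$. As $a\le2^g\ell^{g+r}$, we can choose $T$ depending only on $r$ and the fixed data such that $(T\log\ell)/2n>c_1\log(2m)+1$. For large $C$ we have $m\le\Delta'$, hence $m\hh(z)\le1$, and the lemma gives $\omega(z)\le m$.
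\end{proof}

\begin{proof}[Proof of Proposition \ref{position}]
Let $Z_m(y)$ be the common zero set of the elements of $V_m$ that vanish at $y$. These sets decrease with $m$. Let $\delta_i(y)$ be the least $m\ge 1$ such that all components of $Z_m(y)$ through $y$ have codimension at least $i$. Then $\delta_1=\omega$, and $[K(y):K]\le(\deg A)\delta_g(y)^g$ by B\'ezout's inequality. So it suffices to prove the following for $1\le i\le g$.

\smallskip
$(*_i)$ \emph{For $0<\eps\le1$ and large $\Delta$, the conditions $\omega(y)\le\Delta$ and $\hh(y)\le\Delta^{-1-\eps}$ imply $\delta_i(y)\le\Delta^{1+\eps}$.}
\smallskip

The case $i=1$ is trivial. Assume $(*_i)$ for some $i<g$, and suppose that $y$ satisfies the two conditions but $\delta_{i+1}(y)>M:=\lfloor\Delta^{1+\eps}\rfloor$. Then $Z_M(y)$ has a $K$-irreducible component $X$ through $y$ of codimension at most $i$. By $(*_i)$ we have $\delta_i(y)\le\Delta^{1+\eps/2}$. Hence $X$ has codimension exactly $i$ and is a component of $Z_{\delta_i(y)}(y)$. Put $d=g-i\ge1$ and $x=(\deg X)^{1/i}$, so that $1\le x\ll\Delta^{1+\eps/2}$.

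Let $\gamma=\eps/10g$. By Lemma \ref{primes} there is a prime $\ell\in[\Delta^\gamma,2\Delta^\gamma]$ with $\deg[\ell]X=\ell^{2d}\deg X$. Put $z=\ell y$. We claim that
\begin{equation}\label{lower}
\delta_i(z)\gg\ell^{2d/i}x .
\end{equation}
If $\delta_i(z)>M/\ell^2$, this holds because $\ell^{2+2d/i}\le\ell^{2g}\ll\Delta^{\eps/5}$. Otherwise let $m=\delta_i(z)$. If $F\in V_m$ vanishes at $z$, then $[\ell]^*F$ has degree at most $M$ and vanishes at $y$, hence on $X$. So $[\ell]X\subseteq Z_m(z)$. Since $[\ell]X$ passes through $z$ and has codimension $i$, it is a component of $Z_m(z)$. B\'ezout's inequality now gives \eqref{lower}.

Next take $r=2g/\gamma$ and $\Delta'=C\ell^{d/i}x$ as in Lemma \ref{insep}, and put $\eps'=\gamma/4g$. We have
\[
\ell^{1/g}\le\Delta'\ll\Delta^{1+0.6\eps},\qquad \Delta'^{\eps'}\le\ell^{1/2g},\qquad \hh(z)\le4\Delta^{-1-0.9\eps}\le\Delta'^{-1-\eps'} .
\]
Lemma \ref{insep} gives $\omega(z)\le\Delta'$. Then $(*_i)$, applied to $z$, $\Delta'$ and $\eps'$, gives $\delta_i(z)\ll\ell^{d/i+1/2g}x$. Since $d/i\ge1/g$, this contradicts \eqref{lower} for large $\Delta$.
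\end{proof}

\section{Local calculations}\label{local}

Let $v\mid p$ be a place of toric rank $t\ge0$. Let $\mathcal O$ be the valuation ring of $K_v$ and $\pi$ a uniformizer. After a finite extension of $K$ we have the following uniformization; see \cite{BL}, \cite[Chapter II]{FC} and \cite[\S4]{Gu10}. We then say that $A$ is \emph{split} at $v$. This property persists under finite extensions. A place of good reduction is split, with $t=0$.

There is an extension $G$ of an abelian scheme $B$ over $\mathcal O$ of dimension $g-t$ by $\mathbb G_m^t$, and a lattice $Y\subset G(K_v)$, such that $A^{an}=G^{an}/Y$. For every finite extension $E/K_v$ the map $G(E)\to A(E)$ is onto. Write $G=\mathrm{Spec}_B\bigoplus_{\chi\in\mathbb Z^t}\mathcal P_\chi$ with algebraically trivial line bundles $\mathcal P_\chi$. The valuations of the torus coordinates define a Galois-invariant homomorphism $\trop:G(\Kb_v)\to\mathbb Q^t$. It maps $G(E)$ into $e^{-1}\mathbb Z^t$, where $e$ is the ramification index of $E/K_v$, and it maps $Y$ onto a subgroup of finite index $\nu$ in $\mathbb Z^t$. We obtain a Galois-invariant homomorphism $\trop:A(\Kb_v)\to\mathbb Q^t/\trop Y$, with
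\begin{equation}\label{kill}
\trop(\nu e\,y)=0\qquad\text{for all }y\in A(E).
\end{equation}

The pull-back of $L$ to $G^{an}$ comes from a rigidified ample line bundle $H$ on $B$. The canonical metric is the model metric of $H$ multiplied by $|\pi|^{Q\circ\trop}$. Here $Q$ is a polynomial of degree at most two with $Q(0)=0$ and positive definite quadratic part. Each $F\in V_m$ has a Fourier expansion $F=\sum_\chi F_\chi$ on $G^{an}$, with $F_\chi\in H^0(B_{K_v},H^m\otimes\mathcal P_\chi)$. Let $a_\chi(F)\in\mathbb Z\cup\{\infty\}$ be the order of $F_\chi$ along the special fiber of $B$, and put
\[
\lambda_\chi(z)=a_\chi(F)+\chi\cdot z+mQ(z).
\]
For $z\in\mathbb Q^t$, the supremum of $\|F_\chi\|$ on $\trop^{-1}(z)$ is $|\pi|^{\lambda_\chi(z)}$, and that of $\|F\|$ is the largest of these numbers.

By Lemma \ref{basis} there is a constant $c_2>0$ such that $\|F\|\le|\pi|^{-T}$ everywhere, for all $F\in\Lambda_m$ and all integers $T\ge c_2\log(2m)$. In this section $T$ is such an integer.

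\begin{Lemma}\label{few}
For each $z\in\mathbb Q^t$ there is a set $\Xi(z)$ of $O((mT)^{t/2})$ characters such that every $F\in\Lambda_m$ has $\lambda_\chi(z)\ge T$ for $\chi\notin\Xi(z)$, and $\lambda_\chi(z)\ge-T$ for all $\chi$. The implied constant is independent of $z$.
\end{Lemma}

\begin{proof}
The bound for $\|F\|$ gives $\lambda_\chi\ge-T$ on $\mathbb Q^t$, and hence on $\mathbb R^t$. Completing the square, we get $\lambda_\chi(z)\ge-T+c|\chi+m\nabla Q(z)|^2/m$, with $c>0$ depending only on $Q$. So we may take for $\Xi(z)$ the set of $\chi$ within distance $\sqrt{2mT/c}$ of $-m\nabla Q(z)$.
\end{proof}

\begin{Lemma}\label{identity}
There is a subgroup $\Lambda'\subseteq\Lambda_m$ with $\log[\Lambda_m:\Lambda']\ll T(T/m)^{t/2}N_m$, whose elements satisfy $\|F(y)\|\le|\pi|^T$ whenever $\trop y=0$.
\end{Lemma}

\begin{proof}
Impose $a_\chi(F)\ge T$ for all $\chi\in\Xi(0)$. We know that $a_\chi(F)\ge-T$, and $F_\chi$ lies in a space of dimension $O(m^{g-t})$. So the logarithm of the index is $O(T(mT)^{t/2}m^{g-t})$.
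\end{proof}

The next lemma is where large ramification is used. A general point with ramification index $e$ and residue degree $f$ imposes about $ef$ conditions. After multiplication by a large power of $p$, only about $m^{t/2}f$ remain. That $p$-th powers turn ramification into congruences is a familiar device; see \cite{AZ} and \cite{Me}.

\begin{Lemma}\label{cluster}
There is a constant $c_3$ with the following property. Let $K_v\subseteq E\subseteq E'$ be finite extensions. Let $f$ be the residue degree of $E/K_v$, and $e'$ the ramification index of $E'/K_v$. Let $x\in A(E')$ and $j\ge0$ be such that $y=p^jx$ lies in $A(E)$. Put $\theta=1+e'/p^j$ if $t<g$, and $\theta=1$ if $t=g$. Then $\Lambda'=\{F\in\Lambda_m:\|F(y)\|\le|\pi|^T\}$ satisfies
\[
\log[\Lambda_m:\Lambda']\ll f\,\theta\,m^{t/2}\,T^{c_3}.
\]
\end{Lemma}

\begin{proof}
Let $W$ and $W'$ be the valuation rings of the maximal unramified extensions of $K_v$ in $E$ and $E'$. The valuation ring of $E'$ is $\mathcal O'=W'[\varpi]$, with $\varpi$ a uniformizer. Lift $x$ to $\tilde x\in G(E')$, put $\tilde y=p^j\tilde x$ and $z=\trop\tilde y$, and let $b\in p^jB(\mathcal O')$ be the image of $\tilde y$.

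Fix once and for all a finite affine cover of $B$ which trivializes $H$ and all $\mathcal P_\chi$. Choose a chart $\mathrm{Spec}\,R$ containing $b$. Then $R=\mathcal O[\xi_1,\dots,\xi_n]$ with $n$ bounded. On the special fiber, $[p^j]$ factors through the $j$-th power of Frobenius, and the residue field is perfect. Hence each $\xi_i(b)$ is a $p^j$-th power in $\mathcal O'/\pi\mathcal O'$. So $\xi_i(b)\in W'[\varpi^{p^j}]+\pi\eta_i$ for some $\eta_i\in\mathcal O'$, and all values of elements of $R$ at $b$ lie in the ring
\[
S=W'[\varpi^{p^j},\pi\eta_1,\dots,\pi\eta_n].
\]
If $t=g$, then $R=\mathcal O$ and we take $S=W'$ instead. In both cases the image of $S$ in $\mathcal O'/\pi^{2T}\mathcal O'$ is generated over $W'$ by at most $(2T)^{n+1}\theta$ monomials.

Let $\mathcal E$ be the fiber of $L^m$ at $y$, a line over $E$, and let $\mathcal E'=\mathcal E\otimes_EE'$. Denote by $\mathcal B$ and $\mathcal B'$ their closed balls of radius $|\pi|^T$. The frame of $H^m\otimes\mathcal P_\chi$ on our chart takes at $\tilde y$ a value $s_\chi\in\mathcal E'$ of norm $|\pi|^{\chi\cdot z+mQ(z)}$. Let $k_\chi$ be the least integer with $\|\pi^{k_\chi}s_\chi\|\le|\pi|^{-T}$. By Lemma \ref{few}, every $F\in\Lambda_m$ has $a_\chi(F)\ge k_\chi$ and
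\[
F(y)\in\mathcal B'+\sum_{\chi\in\Xi(z)}S\,\pi^{k_\chi}s_\chi .
\]
So the $W'$-span of the values $F(y)$ in $\mathcal E'/\mathcal B'$ has length at most $l=|\Xi(z)|(2T)^{n+2}\theta$.

The field $W'\otimes_WE$ is unramified over $E$, so $W'\otimes_W(\mathcal E/\mathcal B)\to\mathcal E'/\mathcal B'$ is injective. Hence the $W$-span of the values $F(y)$ in $\mathcal E/\mathcal B$ also has length at most $l$. It contains $\Lambda_m/\Lambda'$ and has at most $|\mathcal O/\pi|^{fl}$ elements.
\end{proof}

\section{Proof of the main results}\label{proofs}

The \emph{weight} of a set $U$ of places of $K(y)$ above $v$ is $\sum_{u\in U}[K(y)_u:K_v]/[K(y):K]$. It is a fixed positive multiple of $\sum_{u\in U}n_u$. The places of an intermediate field lying below $U$ have at least the same weight as $U$.

\begin{Proposition}\label{small}
Let $A$ be split at $v$ with $t\ge1$. Suppose that $\trop y=0$ at a set of places above $v$ of weight at least $\rho>0$.
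\begin{itemize}
\item[i)] If $y$ is not a torsion point, then $\hh(y)\gg\rho^\kappa$.
\item[ii)] If $y$ is a torsion point, then $[K(y):K]\ll\rho^{-10g}$.
\end{itemize}
\end{Proposition}

\begin{proof}
We may assume that $\rho$ is small. Put $T=\lceil\rho^{-2}\rceil$ and $m=\lceil\rho^{-5}\rceil$. We may also assume that $\hh(y)\le m^{-2}$. For the subgroup of Lemma \ref{identity} we have $\beta\ll\rho^{-1/2}$ and $\Gamma\sum n_u\gg\rho T\ge\rho^{-1}$. So Lemma \ref{aux} gives $\omega(y)\le m$. Proposition \ref{position} with $\eps=1$ now gives $[K(y):K]\ll m^{2g}\ll\rho^{-10g}$. This proves ii). Part i) follows from Masser's bound $\hh(y)\gg[K(y):K]^{-2g-2}$; see \cite{Ma,GR}.
\end{proof}

Multiplication by $p$ may destroy ramification, so we need a condition which prevents this. We say that $P$ is \emph{$b$-stable at $v$} if, for every $j$, all ramification indices of $K(P)/K(p^jP)$ at places above $v$ are at most $b$.

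\begin{Proposition}\label{large}
Let $A$ be split at $v$ with $t\ge0$, and fix $b\ge1$ and $0<\eta<1$. Let $P$ be a non-torsion point of degree $D$ which is $b$-stable at $v$. Suppose that the places $u\mid v$ of $K(P)$ with $e_{u\mid v}\ge D^{t/2g+\eta}$ have weight at least $1/2$. Then $\hh(P)\gg D^{-(t+1)/g-2\eta}$. If $t=g$, then even $\hh(P)\gg D^{-1/g}$.
\end{Proposition}

\begin{proof}
By Northcott's theorem we may assume that $D$ is large. Put $e_0=D^{t/2g+\eta}$. If $t<g$, let $j$ be maximal with $p^j\le e_0$; if $t=g$, let $j=0$. Put $y=p^jP$ and $D'=[K(y):K]$. It suffices to prove that $\hh(y)>D'^{-1/g}$, so assume the contrary.

Let $U$ be the set of places of $K(y)$ below the given ones. For $u'\in U$ choose a given place $u$ above it. Then $e_0\le e_{u\mid v}\le b\,e_{u'\mid v}$. In particular $D'\ge e_0/b$ is large. Put
\[
m=\lceil D'^{(1-\eta/2)/g}\rceil,\qquad T=\lceil(\log D')^2\rceil .
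\]
We apply Lemma \ref{cluster} with $E=K(y)_{u'}$ and $E'=K(P)_u$. In both cases $\theta\ll e_{u'\mid v}/e_0$. Let $\Lambda'$ be the intersection of the resulting subgroups over all $u'\in U$. Since $\sum e_{u'\mid v}f_{u'\mid v}\le D'$, its index is at most $\exp(\beta N_m)$ with
\[
\beta\ll T^{c_3}\,\frac{D'}{e_0}\,m^{t/2-g}\le T^{c_3}D'^{\,1-\frac t{2g}-\eta-(1-\frac\eta2)(1-\frac t{2g})}\le T^{c_3}D'^{-\eta/2}.
\]
Moreover $\Gamma\sum n_{u'}\gg T$ and $m\hh(y)\le2$. So Lemma \ref{aux} gives $\omega(y)\le m$. As $m^{1+\eta/2}\ll D'^{(1-\eta^2/4)/g}$, we can apply Proposition \ref{position} with $\Delta=m$ and $\eps=\eta/2$. It yields $D'\ll D'^{1-\eta^2/4}$, which is false for large $D'$.
\end{proof}

\begin{Proposition}\label{combined}
Let $A$ be split at $v$ with $t\ge1$, and fix $b\ge1$ and $\eps>0$. Every non-torsion point $P$ of degree $D$ which is $b$-stable at $v$ satisfies
\[
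\hh(P)\gg J_v(P)^{-\kappa}D^{-\min\{t+1,g\}/g-\eps}.
\]
\end{Proposition}

\begin{proof}
We may assume $\eps<1$. Put $\eta=\eps/2$. If Proposition \ref{large} applies, we are done. Otherwise there is an $e<D^{t/2g+\eta}$ such that the places with $e_{u\mid v}=e$ have weight at least $1/(2J_v(P))$. By \eqref{kill} and Proposition \ref{small} i),
\[
\nu^2e^2\,\hh(P)=\hh(\nu eP)\gg J_v(P)^{-\kappa}.\qedhere
\]
\end{proof}

It remains to reduce to stable points. Call $P$ \emph{reduced} if $[K(P):K(pP)]\le p$.

\begin{Lemma}\label{descent}
Let $A$ be defined over $K_0$ and split at $v_0\mid p$, with $t\ge1$. There is an $s\ge2$ such that the following holds over $K=K_0(A[p^s])$, for every $P\in A(\Kb)$.
\begin{itemize}
\item[i)] Some multiple $P'=p^jP$ is reduced and satisfies $[K(P'):K]\,\hh(P')\le[K(P):K]\,\hh(P)$. The extension $K(P)/K(P')$ is a tower of Galois $p$-extensions.
\item[ii)] If $P$ is reduced, it is $p^s$-stable at some place $v\mid v_0$ of $K$.
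\end{itemize}
\end{Lemma}

\begin{proof}
By Proposition \ref{small} ii) and Northcott's theorem, only finitely many torsion points have $\trop=0$ at all places above $v_0$. Choose $s\ge2$ such that none of them has order $p^s$.

Put $\mathcal G_j=\Gal(\Kb/K(p^jP))$. The map $\phi_j:\mathcal G_{j+1}\to A[p]$, $\sigma\mapsto p^j(\sigma P-P)$, is a homomorphism with kernel $\mathcal G_j$. So $K(p^jP)/K(p^{j+1}P)$ is Galois, with group isomorphic to the image $I_j$ of $\phi_j$. If a point is not reduced, multiplication by $p$ therefore divides its degree by at least $p^2$, while it multiplies its height by $p^2$. This proves i).

Every $\sigma\in\Gal(\Kb/K)$ is congruent to $1$ modulo $p^2$ on the $p$-adic Tate module. Hence $1+\sigma+\dots+\sigma^{p-1}=p\alpha$ there, with $\alpha\equiv1\pmod p$. If $\sigma P-P$ has $p$-power order, we obtain
\begin{equation}\label{power}
\sigma^pP-P=p\,\alpha(\sigma P-P).
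\end{equation}
In particular $\phi_{j-1}(\sigma^p)=\phi_j(\sigma)$ for $\sigma\in\mathcal G_{j+1}$, so $I_j\subseteq I_{j-1}$.

Now let $P$ be reduced. Then $|I_j|\le p$ for all $j$. If $I_{s-1}=0$, then $[K(P):K(p^jP)]\le p^s$ for all $j$, and any $v$ will do. Otherwise consider the homomorphism $\mathcal G_s\to A[p^s]$, $\sigma\mapsto\sigma P-P$. Its image has at most $p^s$ elements and contains a point $\tau$ of order $p^s$, so it is generated by $\tau$. By the choice of $s$ there is a place $v\mid v_0$ of $K$ at which $\trop\tau\ne0$.

Let $\mathcal D$ be a decomposition group above $v$, and let $\sigma\in\mathcal D\cap\mathcal G_j$. Suppose that $\sigma P-P$ has order at least $p^s$. By \eqref{power}, some power $\sigma'$ of $\sigma$ moves $P$ by a point of order exactly $p^s$, that is, by a generator of $\langle\tau\rangle$. But $\trop$ is invariant under $\mathcal D$, so $\trop(\sigma'P-P)=0$. This is a contradiction. Hence $\mathcal D\cap\mathcal G_j\subseteq\mathcal G_s$, and all local degrees of $K(P)/K(p^jP)$ above $v$ are at most $[\mathcal G_s:\mathcal G_0]\le p^s$.
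\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Write $v_0$ for the given place, and $J=J_{v_0}(P)$. We extend the ground field first so that $A$ becomes split at a place above $v_0$, and then as in Lemma \ref{descent}. Call the new field $K$. The degree of $P$ does not increase. Ramification indices change by factors from a fixed finite set, so $J_v(P)\ll J$ for all places $v\mid v_0$ of $K$.

Let $P'$ be as in Lemma \ref{descent} i), let $D'\le D$ be its degree, and choose $v$ for $P'$ by part ii). Only finitely many $v$ can occur. The ramification indices of $K(P')$ and of $K(P)$ above $v$ have the same prime-to-$p$ parts, so $J_v(P')\ll J\log(2D')$. Proposition \ref{combined} gives
\begin{equation}\label{final}
D\,\hh(P)\ge D'\,\hh(P')\gg J_v(P')^{-\kappa}\,D'^{\,1-\min\{t+1,g\}/g-\eps/2}.
\end{equation}
The right-hand side is $\gg J^{-\kappa}D^{-\eps}$. If $t\le g-2$ and we take $\eps=1/g$, it is $\gg J^{-\kappa}$.
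\end{proof}

\begin{proof}[Proof of Theorem \ref{solvable}]
The point $P'$ of the preceding proof is solvable over the enlarged field $K$. By \eqref{final} it suffices to show that $J_v(P')\ll D'^{\eta}$ for every $\eta>0$.

Choose a maximal chain of fields $K=K_0\subset K_1\subset\dots\subset K_r=K(P')$, and let $G_i$ be the Galois group of the normal closure of $K_i/K_{i-1}$. It is a solvable primitive permutation group of degree $[K_i:K_{i-1}]$. By the theorem of P\'alfy and Wolf \cite{Pa,Wo}, such a group has order at most $[K_i:K_{i-1}]^4$. Every ramification index of $K_i/K_{i-1}$ divides $|G_i|$. Hence every ramification index of $K(P')/K$ divides the integer $\prod_i|G_i|\le D'^4$, which has $O(D'^\eta)$ divisors.
\end{proof}

\section{Corollaries and further results}\label{more}

\begin{Corollary}
Let $A/K$ be an abelian variety such that no simple factor of $A_{\Kb}$ has potentially good reduction everywhere. Then $\hh(P)\gg D^{-1-\eps}$ for all non-torsion $P\in A(K^{sol})$ of degree $D$. If every simple factor $A_i$ has a place of toric rank between $1$ and $\dim A_i-2$, then $\hh(P)\gg D^{-1}$.
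\end{Corollary}

\begin{proof}
Over a finite extension of $K$ there is an isogeny $A\to\prod A_i$. Some component $P_i$ of the image of $P$ is non-torsion. It is solvable of degree at most $D$, and $\hh(P)\gg\hh(P_i)$. Now apply Theorem \ref{solvable}.
\end{proof}

\begin{Corollary}
Let $f\in K(x)$ be a Latt\`es map associated to an elliptic curve with non-integral $j$-invariant. Then $\hh_f(\alpha)\gg[K(\alpha):K]^{-1-\eps}$ for all $\alpha\in K^{sol}$ which are not preperiodic.
\end{Corollary}

\begin{proof}
We may assume that the curve and its map to $\mathbb P^1$ are defined over $K$. Let $P$ be a point above $\alpha$. Then $\hh_f(\alpha)$ is a fixed positive multiple of $\hh(P)$, and $[K(P):K(\alpha)]$ is bounded. The proof of Theorem \ref{solvable}, applied to $K(\alpha)$, therefore gives $J_v(P)\ll[K(\alpha):K]^\eta$ for every $\eta>0$. Now use Theorem \ref{general}.
\end{proof}

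\begin{Remark}
Fix $n\ge5$. By the theorem of Babai, Cameron and P\'alfy \cite{BCP}, a primitive group of degree $d$ which does not have the alternating group $\mathfrak A_n$ as a subquotient has order at most $d^{c(n)}$. So Theorem \ref{solvable} and both corollaries hold, with the same proofs and with constants depending on $n$, for all points whose Galois group does not involve $\mathfrak A_n$.
\end{Remark}

For tamely ramified points no descent is needed, and the exponents improve. Part ii) below reaches the exponent conjectured by David and Hindry, up to $\eps$, on every geometrically simple abelian variety.

\begin{Theorem}
Let $A$ be geometrically simple and fix $\eps,\eta>0$. Let $P$ be a non-torsion point of degree $D$ such that $v$ is tamely ramified in $K(P)$.
\begin{itemize}
\item[i)] If $A$ has toric rank $t\ge1$ at $v$, then $\hh(P)\gg J_v(P)^{-\kappa}D^{-(t+1)/g-\eps}$. If moreover $P\in A(K^{sol})$, then $\hh(P)\gg D^{-(t+1)/g-\eps}$.
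\item[ii)] If $A$ has good reduction at $v$, and the places $u\mid v$ with $e_{u\mid v}\ge D^\eta$ have weight at least $1/2$, then $\hh(P)\gg D^{-1/g-\eps}$.
\end{itemize}
\end{Theorem}

\begin{proof}
Tameness is preserved by extension of the ground field, so in i) we may assume that $A$ is split at $v$. Put $K'=K(A[p])$. Since $K'(P)/K'(p^jP)$ is a tower of Galois $p$-extensions, the prime-to-$p$ part of any ramification index of $K(P)/K(p^jP)$ is at most $[K':K]$. So $P$ is $[K':K]$-stable at $v$. Part i) now follows from Proposition \ref{combined} and the bound for $J_v$ in the proof of Theorem \ref{solvable}. Part ii) is Proposition \ref{large} with $t=0$, after decreasing $\eta$ so that $2\eta\le\min\{\eps,1\}$.
\end{proof}

\begin{thebibliography}{Gu10}\small
\bibitem[AD]{AD} F. Amoroso, S. David, \emph{Minoration de la hauteur normalis\'ee dans un tore}, J. Inst. Math. Jussieu 2 (2003).
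\bibitem[AV]{AV} F. Amoroso, E. Viada, \emph{Small points on subvarieties of a torus}, Duke Math. J. 150 (2009).
\bibitem[AZ]{AZ} F. Amoroso, U. Zannier, \emph{A relative Dobrowolski lower bound over abelian extensions}, Ann. Scuola Norm. Sup. Pisa 29 (2000).
\bibitem[BCP]{BCP} L. Babai, P. Cameron, P. P\'alfy, \emph{On the orders of primitive groups with restricted nonabelian composition factors}, J. Algebra 79 (1982).
\bibitem[Ba]{Ba} M. Baker, \emph{Lower bounds for the canonical height on elliptic curves over abelian extensions}, Int. Math. Res. Not. (2003).
\bibitem[BL]{BL} S. Bosch, W. L\"utkebohmert, \emph{Degenerating abelian varieties}, Topology 30 (1991).
\bibitem[Ch]{Ch} M. Chardin, \emph{Une majoration de la fonction de Hilbert et ses cons\'equences pour l'interpolation alg\'ebrique}, Bull. Soc. Math. France 117 (1989).
\bibitem[Da]{Da} S. David, \emph{Points de petite hauteur sur les courbes elliptiques}, J. Number Theory 64 (1997).
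\bibitem[DH]{DH} S. David, M. Hindry, \emph{Minoration de la hauteur de N\'eron-Tate sur les vari\'et\'es ab\'eliennes de type C.M.}, J. Reine Angew. Math. 529 (2000).
\bibitem[Do]{Do} E. Dobrowolski, \emph{On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. 34 (1979).
\bibitem[FC]{FC} G. Faltings, C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.
\bibitem[Ga]{Ga} A. Galateau, \emph{Une minoration du minimum essentiel sur les vari\'et\'es ab\'eliennes}, Comment. Math. Helv. 85 (2010).
\bibitem[GM]{GM} A. Galateau, V. Mah\'e, \emph{Some consequences of Masser's counting theorem on elliptic curves}, Math. Z. 285 (2017).
\bibitem[GR]{GR} \'E. Gaudron, G. R\'emond, \emph{Nombre de petits points sur une vari\'et\'e ab\'elienne}, J. Inst. Math. Jussieu (2025).
\bibitem[Gu07]{Gu07} W. Gubler, \emph{The Bogomolov conjecture for totally degenerate abelian varieties}, Invent. Math. 169 (2007).
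\bibitem[Gu10]{Gu10} W. Gubler, \emph{Non-archimedean canonical measures on abelian varieties}, Compos. Math. 146 (2010).
\bibitem[HS]{HS} M. Hindry, J. Silverman, \emph{On Lehmer's conjecture for elliptic curves}, S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989, Birkh\"auser, 1990.
\bibitem[La]{La} M. Laurent, \emph{Minoration de la hauteur de N\'eron-Tate}, S\'eminaire de Th\'eorie des Nombres, Paris 1981--1982, Birkh\"auser, 1983.
\bibitem[Lo]{Lo} N. Looper, \emph{Arakelov-Green's functions for dynamical systems on projective varieties}, preprint, 2024.
\bibitem[Ma]{Ma} D. Masser, \emph{Small values of the quadratic part of the N\'eron-Tate height on an abelian variety}, Compositio Math. 53 (1984), and letter to D. Bertrand, 1986.
\bibitem[Me]{Me} J. Mello, \emph{An elliptic Lehmer bound of exponent one at a supersingular prime}, arXiv:2611.32749.
\bibitem[Pa]{Pa} P. P\'alfy, \emph{A polynomial bound for the orders of primitive solvable groups}, J. Algebra 77 (1982).
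\bibitem[Po]{Po} L. Pottmeyer, \emph{Heights of points with bounded ramification}, Ann. Sc. Norm. Super. Pisa 14 (2015); corrected version on arXiv.
\bibitem[Wo]{Wo} T. Wolf, \emph{Solvable and nilpotent subgroups of $GL(n,q^m)$}, Canad. J. Math. 34 (1982).
\end{thebibliography}
\end{document}
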